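\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage,palatino}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage[capitalize]{cleveref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\crefname{claim}{Claim}{Claims}
\crefname{fact}{Fact}{Facts}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Had}{\mathsf{H}}
\newcommand{\forr}{\operatorname{forr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Maj}{\operatorname{Maj}}
\newcommand{\Next}{\operatorname{Next}}
\newcommand{\sort}{\mathrm{S}}

\title{One Exact Query Outruns the Polynomial Hierarchy}
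\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{extremal Forrelation problem}, two Boolean functions on $n$ bits have Forrelation $1$ or $-1$, and the task is to say which. A single quantum query does this with certainty. Girish and Servedio (ITCS 2026) conjectured that the problem is also hard for constant-depth circuits, yet the instances behind their query lower bound are solved by a DNF of size $2^{O(n^2)}$. We prove that depth-$d$ circuits need size $\exp(2^{n^{c}/d})$, even on average, for an absolute constant $c>0$. This establishes their conjecture with $n^c$ in place of $\Omega(n)$, and gives an oracle relative to which \emph{one} error-free quantum query decides a language outside the polynomial hierarchy. The proof combines a new family of bent functions with a new criterion for fooling $\mathsf{AC}^0$.
\end{abstract}

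\section{Introduction}

How little does a quantum algorithm need in order to escape classical computation? The cheapest algorithm imaginable makes one query and never errs. On the classical side, a natural target is the whole polynomial hierarchy $\mathsf{PH}$. In the query model, $\mathsf{PH}$ corresponds to constant-depth ($\mathsf{AC}^0$) circuits of size $2^{\poly(n)}$ that read the truth table of the oracle~\cite{FSS84}.

Aaronson~\cite{Aar10} introduced \emph{Forrelation} with this target in mind. The quantity $\forr(f,g)\in[-1,1]$ measures how well $g$ matches the Fourier transform of $f$, and a one-query quantum algorithm accepts with probability $(1+\forr(f,g))/2$. Raz and Tal~\cite{RT22} proved that $\mathsf{AC}^0$ cannot detect Forrelation, which separated $\mathsf{BQP}$ from $\mathsf{PH}$ relative to an oracle. Their instances are rounded Gaussians, whose Forrelation is far from $\pm1$, so the quantum algorithm errs on them.

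The error disappears in the \emph{extremal} case $\forr(f,g)=\pm1$, where $f$ must be a bent function and $g$ must be its dual, up to sign. Girish and Servedio~\cite{GS26} proved that this case needs $\widetilde\Omega(2^{n/4})$ randomized queries. Canonne, Chen and Mestre~\cite{CCM26} raised the bound to $2^{(1/2-o(1))n}$ for non-adaptive algorithms, and encouraged the study of wider classes of bent functions. Girish and Servedio also conjectured an exact counterpart of the Raz--Tal theorem: that extremal Forrelation requires depth-$d$ circuits of size $\exp(2^{\Omega(n/d)})$. To our knowledge, nothing ruled out circuits of constant depth and size $2^{\poly(n)}$. We rule them out.

\begin{theorem}[Main Result (Informal, see \cref{thm:main})]\label{thm:informal}
There is an absolute constant $c>0$ such that depth-$d$ circuits for extremal Forrelation have size at least $\exp(2^{n^c/d})$. Consequently, relative to some oracle, one exact quantum query decides a language outside $\mathsf{PH}$.
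\end{theorem}

\noindent This falls short of the conjectured bound in one respect: we obtain $n^c$, for a small $c$, where the conjecture has $\Omega(n)$. Whether the linear exponent holds remains open.

\paragraph{Why insist on a single query?} Two recent papers place exact quantum computation outside $\mathsf{PH}$ using more queries. Mantri~\cite{Man26} uses a recursive addressing problem, with an unbounded number of queries. Oral and Podder~\cite{OP26} use three queries, for the promise $\forr(f,g)=\pm\frac12$, and obtain their instances by repairing approximate ones. A single query leaves no room for amplitude amplification or uncomputation. The promise $\forr(f,g)=\pm1$ is a system of $2^n$ linear equations rather than one numerical condition, and we must produce Boolean solutions to all of them that still look random. As a result, \cref{thm:informal} is also a statement about bent functions. Since $\forr(f,g)=g(0)\cdot\operatorname{sign}\sum_x f(x)$ on extremal instances, it shows that Majority remains hard for $\mathsf{AC}^0$ when its input is promised to be bent.

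\paragraph{Additional results.} Braverman~\cite{Bra10} proved that a distribution fools $\mathsf{AC}^0$ if its low-degree Fourier coefficients \emph{vanish}. This cannot apply to Forrelation, which is detected by a polynomial of degree two. The method of Raz and Tal tolerates small nonzero coefficients, but relies on the Gaussian structure of their distribution. We prove a criterion that has neither restriction. Write $\widehat\mu(S)=\E_{x\sim\mu}\prod_{i\in S}x_i$.

\begin{theorem}\label{thm:fool}
There is an absolute constant $c_0$ for which the following holds. Let $b\ge2$, $0<\eta\le\frac12$, $s\ge N\ge2$ and $1\le d\le\log s$, and put $B=(\log(s/\eta))^{c_0d}$. Suppose that a distribution $\mu$ on $\{\pm1\}^N$ satisfies
\[
 \Big(\sum_{|S|=\ell}|\widehat\mu(S)|^b\Big)^{1/b}\le(\eta/B)^\ell\qquad\text{for all }1\le\ell\le B^{\sqrt b}.
\]
Then every circuit of size $s$ and depth $d$ has acceptance probabilities under $\mu$ and under the uniform distribution that differ by at most $40\eta$.
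\end{theorem}

\noindent Nothing is assumed about the higher levels. As a second application, we show that the Nisan--Wigderson generator with the Majority predicate fools $\mathsf{AC}^0$, as conjectured by Fefferman and Umans~\cite{FU10}.

\paragraph{Notation.} Logarithms are in base 2 and $n$ is even. Boolean functions take values in $\{\pm1\}$, except for circuits, which output $0$ or $1$. We write $\tr$ for the trace of a matrix and $\Tr\colon\F_q\to\F_2$ for the field trace. Expectations without a subscript are over the uniform distribution.

\subsection{High-level overview}

\paragraph{Refresher: why the known instances are easy for circuits.} Suppose that $f$ is bent and equals $\pm(-1)^{\langle x,y\rangle}$ on a subspace of dimension $n/2$, for some $y$. By Poisson summation, the dual of $f$ takes the same sign at $y$. A DNF can therefore guess the subspace and $y$, check the values of $f$, and read $g(y)$. This DNF has size $2^{O(n^2)}$ and solves all the instances of~\cite{GS26,CCM26}. So we need bent functions with no such short certificate.

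\subsubsection{Building the hard instances}\label{sec:construction}

We first build two tables $\Psi_0,\Psi_1$ that look random but are tied by an exact linear relation, and then turn them into a bent function and its dual. Fix a large integer $m$.

\begin{enumerate}
\item \emph{The predicate.} The function $\sort(x)=\frac12(x_1x_3+x_1x_4+x_2x_3-x_2x_4)$ maps $\{\pm1\}^4$ to $\{\pm1\}$. Its $h$-fold composition $\sort_h$ has $4^h$ inputs and real degree $2^h$. Let $h_1=14$, let $h_2$ be the least integer with $(3/2)^{h_2}\ge128m^2$, and set
\[
 \delta=m2^{h_2},\qquad k_1=\delta/2^{h_1},\qquad k_2=\delta/2^{h_2}=m.
\]
Let $\Gamma_i$ be the product of $k_i$ copies of $\sort_{h_i}$, and let $\Gamma=\Gamma_1\Gamma_2$, with all copies on disjoint variables. Then $\Gamma$ has degree $2\delta$. We call its inputs \emph{leaves}.

\item \emph{The code.} Set
\[
 \Delta=4\delta,\qquad \kappa=4m\Delta,\qquad A=m\kappa,\qquad Q=2A^2 .
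\]
Give each leaf one \emph{pointer block} and $Q$ \emph{data blocks} of its own, and number all the blocks $0,\dots,L-1$. Let $q$ be the least power of two exceeding $L(\kappa+1)$, and let $\gamma$ generate $\F_q^*$. Block $j$ of a polynomial $P\in\F_q[X]$ is
\[
 P_{[j]}=\big(P(\gamma^{j(\kappa+1)+i})\big)_{0\le i<2m}\in\F_q^{2m}.
\]
This is a folded Reed--Solomon code~\cite{GR08}, with gaps between the blocks. All of $\delta,\kappa,A,Q,L,q$ are polynomial in $m$.

\item \emph{The randomness.} For each block $j$, draw an independent uniformly random function $y_j$ on $\F_q^{2m}$. Its values lie in $[Q]$ for a pointer block, and in $\{\pm1\}$ for a data block. Given $x\in(\F_q^{2m})^L$, a leaf with pointer block $j_0$ and data blocks $j_1,\dots,j_Q$ computes $i=y_{j_0}(x_{j_0})$, \emph{selects} block $j_i$, and takes the value $y_{j_i}(x_{j_i})$. Let $\Phi(x)$ be $\Gamma$ applied to these values.
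\end{enumerate}
Let $\mathcal P$ consist of the $N=2q^\kappa$ polynomials $eX^\kappa+\sum_{i<\kappa}P_iX^i$ with $e\in\{0,1\}$, and define
\[
 \Psi(P)=\Phi(P_{[0]},\dots,P_{[L-1]}),\qquad P\in\mathcal P .
\]
We write $\mu$ for the distribution of $\Psi\in\{\pm1\}^N$, and $\Psi_0,\Psi_1\colon\F_q^\kappa\to\{\pm1\}$ for its two halves $e=0$ and $e=1$. For a secret sign $\epsilon\in\{\pm1\}$, the instance is
\begin{equation}\label{eq:instance}
 f(x)=\phi(x)\,\Psi_0(\Lambda(x)),\qquad g(x)=\epsilon\,\phi'(x)\,\Psi_1(\Lambda'(x)),
\end{equation}
where $\phi,\phi',\Lambda,\Lambda'$ are fixed functions of $n=\poly(m)$ bits, supplied by \cref{lem:embed}.

\paragraph{What is each ingredient for?} The table $\Psi$ is a generator in the style of Nisan and Wigderson~\cite{NW94}. The low degree of $\Gamma$ produces the linear relation. Short certificates are avoided because $\sort_h$, a function of Ambainis~\cite{Amb06}, has degree $2^h$ but no certificate shorter than $3^h$~\cite{OWZST14}. A similar gap underlies the rank versus communication separation of~\cite{NW95}. The code plays two roles: it expands, and its dual can be decoded algebraically. (Yamakawa and Zhandry~\cite{YZ24} use folded Reed--Solomon codes in a similar double role.) Finally, $\Gamma_2$ makes every low-degree coefficient of $\mu$ small, while $\Gamma_1$ and the pointers make most of them far smaller.

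\subsubsection{The proof in outline}

\noindent\textbf{An exact relation.} Every Fourier character of $\Phi$ is a sparse vector, so it is determined by its syndrome. It follows that $\Psi_1$ is obtained from $\Psi_0$ by a Fourier transform, a change of signs computed by a Reed--Solomon decoder, and a second Fourier transform (\cref{lem:relation}).

\smallskip\noindent\textbf{Two transforms for the price of one.} Forrelation offers only one Fourier transform. We run the decoder as a measurement-based computation in which earlier outcomes are fed forward \emph{linearly}. Linear feed-forward can be absorbed into a change of variables, so the whole computation collapses to one Fourier transform on polynomially many bits (\cref{lem:embed}). This is where the bent functions come from.

\smallskip\noindent\textbf{Pseudorandomness.} \cref{lem:moments} verifies the hypothesis of \cref{thm:fool} for $\mu$, with $b=O(m\log m)$ and for all levels up to $2^{m/2}$. The square root in \cref{thm:fool} is essential here, since $B^b$ would exceed that range. To prove \cref{thm:fool} we follow Braverman's argument, but replace Fourier truncation by an approximation that also controls the coefficients of its square. We obtain this approximation by analytic continuation in the noise rate.

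\paragraph{Organization of the paper.} \cref{sec:prelim} collects definitions and the results we quote. \cref{sec:main} proves \cref{thm:informal,thm:fool}. \cref{app:nw} treats the Majority generator.

\section{Preliminaries}\label{sec:prelim}

\subsection{Boolean Functions and Circuits}

\begin{definition}[Extremal Forrelation]
For $f,g\colon\F_2^n\to\{\pm1\}$, let
\[
 (\Had f)(y)=2^{-n/2}\sum_x f(x)(-1)^{\langle x,y\rangle},\qquad \forr(f,g)=2^{-n}\sum_y(\Had f)(y)\,g(y).
\]
Since $\Had$ is orthogonal, $\forr(f,g)=\pm1$ exactly when $g=\pm\Had f$. In that case $f$ is called \emph{bent}, and $\Had f$ is its \emph{dual}. The extremal Forrelation problem is to determine the sign, given the two truth tables.
\end{definition}

Circuits have AND and OR gates of unbounded fan-in, with negations at the inputs. Their size is the number of gates. We quote two results about them. A \emph{$\pi$-random restriction} leaves each variable free with probability $\pi$, and otherwise fixes it to a uniform value.

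\begin{fact}[\cite{Ros19,HMS23}]\label{fact:crit}
For a circuit $F$ of size $s\ge2$ and depth $d$ there is a number $\beta=O(\log s)^d$, $\beta\ge1$, such that for all $\pi$ and $t$, a $\pi$-random restriction of $F$ has decision-tree depth at least $t$ with probability at most $(\pi\beta)^t$. We say that $F$ is \emph{$\beta$-critical}.
\end{fact}

\begin{fact}[\cite{Bra10}]\label{fact:brav}
Let $C$ be a circuit of size $s\ge N\ge2$ and depth $d$ on $\{\pm1\}^N$, let $\nu$ be any distribution on its inputs, and let $0<\eta\le\frac12$. For some $D=(\log(s/\eta))^{O(d)}$, there are a real polynomial $p$ of degree at most $D$ with $\|p\|_\infty\le2^D$, and a circuit $E$ of depth $d+3$ and size $\poly(s,D)$, such that $\Pr_\nu[E=1]\le\eta$ and $p(x)=C(x)$ whenever $E(x)=0$.
\end{fact}

For $\rho\in\mathbb C$, the noise operator $T_\rho$ multiplies the Fourier coefficient at $S$ by $\rho^{|S|}$. We use the hypercontractive inequality $\|T_{\sqrt{a-1}}h\|_2\le\|h\|_a$ for $1<a\le2$ (see~\cite{OD14}). It also holds for complex-valued $h$, because $|T_\rho h|\le T_\rho|h|$ for $0\le\rho\le1$.

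\subsection{Branching Programs}

\begin{definition}[Program]
A \emph{program} over a ring of characteristic two is a directed acyclic graph with a source and a sink, whose edges are labelled by $\F_2$-affine functions of the input with values in the ring. Its value is the sum, over all paths from source to sink, of the ordered product of the labels. Its size is the number of vertices.
\end{definition}

The sum and the product of two programs have size at most the sum of their sizes. Number the vertices of a program of size $\ell$ topologically, from the source $1$ to the sink $\ell$, and let $M$ be the identity plus its matrix of labels. Then its value is $(M^{-1})_{1,\ell}$. Over $\F_q$, the determinant of a matrix with affine entries has a program of polynomial size~\cite{MV97}.

\section{Main result: a constant-depth lower bound for extremal Forrelation}\label{sec:main}

\subsection{The Result}

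\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all large even $n$, there is a distribution over bent functions $f$ on $n$ bits with the following property. Every circuit $C$ of depth $d\le n^c$ and size at most $\exp(2^{n^c/d})$ satisfies
\[
 \big|\Pr[C(f,\Had f)=1]-\Pr[C(f,-\Had f)=1]\big|\le2^{-n^c}.
\]
\end{theorem}

\begin{corollary}\label{cor:oracle}
There are an oracle $O$ and a language outside $\mathsf{PH}^O$ that a polynomial-time quantum algorithm decides with certainty, using one query to $O$.
\end{corollary}

\paragraph{The plan.} \cref{sec:relation,sec:embed} show that~\eqref{eq:instance} is an extremal instance. \cref{sec:collisions,sec:moments} bound the Fourier coefficients of $\mu$. \cref{sec:fool} proves \cref{thm:fool} and can be read on its own. \cref{sec:together} combines the pieces.

\subsection{Each Table Determines the Other}\label{sec:relation}

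Let $r=\kappa\log q$. Using dual bases, we identify both $P$ and $\sigma$ in $\F_q^\kappa$ with vectors in $\F_2^r$, so that $\langle\sigma,P\rangle=\Tr\sum_{i<\kappa}\sigma_iP_i$. Call $D\colon\F_2^r\to\F_2$ a \emph{$(t,w)$-trace} if $D(\sigma)=\tr(A_1(\sigma)\cdots A_t(\sigma))$ for some affine maps $A_i\colon\F_2^r\to\F_2^{w\times w}$.

\begin{lemma}\label{lem:relation}
There is a $(t,w)$-trace $D$, with $t,w\le\poly(m)$, such that for every choice of the functions $y_j$ and every $\sigma$ we have $\widehat{\Psi_1}(\sigma)=(-1)^{D(\sigma)}\widehat{\Psi_0}(\sigma)$.
\end{lemma}
\begin{proof}
The value of a leaf is a sum of functions of two blocks, and $\Gamma$ has degree $2\delta$. So $\Phi$ is a sum of functions of at most $\Delta$ blocks, that is, of at most $2m\Delta=\kappa/2$ field elements. Index these field elements by their evaluation points $\alpha$, which are distinct. Then $\Phi$ is a linear combination of characters $(-1)^{\Tr\sum_\alpha\xi_\alpha x_\alpha}$ in which $\xi$ has at most $\kappa/2$ nonzero entries. At the polynomial $eX^\kappa+\sum_{i<\kappa}P_iX^i$, such a character equals
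\[
 (-1)^{\langle\sigma,P\rangle+e\Tr\sigma_\kappa},\qquad\text{where }\sigma_i=\sum_\alpha\xi_\alpha\alpha^i\text{ and }\sigma=(\sigma_0,\dots,\sigma_{\kappa-1}).
\]
It therefore suffices to express $\Tr\sigma_\kappa$ as a trace of $\sigma$.

We use Peterson's decoder~\cite{Pet60}. For $1\le k\le\kappa/2$, let $H_k=(\sigma_{i+j})_{0\le i,j<k}$. Let $\bar H_k$ be $H_k$ bordered by the column $u=(\sigma_{k+i})_{i<k}$, the row $v=(\sigma_{\kappa-k+i})_{i<k}$, and a zero in the corner. Suppose that $\xi$ has exactly $k\geq1$ nonzero entries. Let $\Xi$ be the diagonal matrix of these entries, and let $V=(\alpha^i)_{\alpha,i<k}$ be the corresponding Vandermonde matrix. Then $H_k=V^{\top}\Xi V$ is invertible, and every larger $H_{k'}$ is singular, having rank at most $k$. Moreover $u=V^\top\Xi(\alpha^k)_\alpha$ and $v^\top=V^\top\Xi(\alpha^{\kappa-k})_\alpha$, so
\[
 \det\bar H_k/\det H_k=vH_k^{-1}u=\sigma_\kappa .
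\]
Hence $\sigma_\kappa=\Next(\sigma)$ in all cases, including $\xi=0$, where
\[
 \Next(\sigma)=\sum_{k=1}^{\kappa/2}\det(\bar H_k)\det(H_k)^{q-2}\prod_{k<k'\le\kappa/2}\big(1-\det(H_{k'})^{q-1}\big).
\]

Squaring all the labels of a program over $\F_q$ squares its value and keeps the labels $\F_2$-affine. The powers $z^{q-2}$ and $z^{q-1}$ are products of at most $\log q$ repeated squares of $z$. So $\Next$ has a program of size $\ell=\poly(m)$. If $U$ is its matrix of labels and $E_{ij}$ are the matrix units, then $\Next=\tr\big(E_{\ell1}(U+E_{\ell\ell})^\ell\big)$. Replacing each field element by its multiplication matrix over $\F_2$ shows that $D=\Tr\circ\Next$ is an $(\ell+1,\ell\log q)$-trace.
\end{proof}

\subsection{From Tables to Bent Functions}\label{sec:embed}

The next proof is phrased as a measurement-based computation~\cite{RB01}, with corrections in the spirit of Speelman's protocols for circuits of low $T$-depth~\cite{Spe16}. Formally, it is only the evaluation of a character sum, one register at a time.

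\begin{lemma}\label{lem:embed}
Let $D\colon\F_2^r\to\F_2$ be a $(t,w)$-trace. There is an $n_0=O(r+t^4w^2)$ such that, for every even $n\ge n_0$, there are $\phi,\phi'\colon\F_2^n\to\{\pm1\}$ and $\Lambda,\Lambda'\colon\F_2^n\to\F_2^r$ with
\begin{equation}\label{eq:embed}
 \Had\big(\phi\cdot(-1)^{\langle\sigma,\Lambda\rangle}\big)=(-1)^{D(\sigma)}\,\phi'\cdot(-1)^{\langle\sigma,\Lambda'\rangle}\qquad\text{for every }\sigma\in\F_2^r .
\end{equation}
\end{lemma}
\begin{proof}
Consider a process on registers with $n$ bits in total. One register, $P\in\F_2^r$, starts with amplitudes $(-1)^{\langle\sigma,P\rangle}$. All the others start with every amplitude equal to $1$. Two operations are allowed, in an order that is fixed in advance and does not depend on $\sigma$.
\begin{itemize}
\item \emph{Add a phase} $\theta$, that is, multiply by $(-1)^\theta$. Here $\theta$ may depend arbitrarily on the unmeasured registers, and \emph{affinely} on the outcomes so far.
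\item \emph{Measure} a register $z_i$ with outcome $o_i$, that is, multiply by $(-1)^{\langle o_i,z_i\rangle}$ and sum over $z_i$.
\end{itemize}
Every register is eventually measured, which leaves one amplitude for each $o\in\F_2^n$.

\begin{claim}\label{claim:defer}
For any such process there are $\phi$ and $\Lambda$, independent of $\sigma$, for which the final amplitudes are $2^{n/2}\,\Had\big(\phi\cdot(-1)^{\langle\sigma,\Lambda\rangle}\big)$.
\end{claim}
\begin{proof}
Number the registers in the order of measurement. An outcome only affects phases on later registers, so the amplitude of $o$ has the form
\[
 \sum_z(-1)^{\langle\sigma,P\rangle+\theta_0(z)+\sum_i\langle o_i,\;z_i+\theta_i(z_{i+1},z_{i+2},\dots)\rangle}.
\]
The map $z\mapsto(z_i+\theta_i(z_{i+1},\dots))_i$ is triangular, hence a bijection of $\F_2^n$. Use it to change variables, and let $\phi=(-1)^{\theta_0}$ and $\Lambda=P$ in the new variables.
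\end{proof}

We now design a process whose final amplitudes are a positive constant times the right-hand side of~\eqref{eq:embed}. Parseval's identity then fixes the constant. We drop positive constant factors, and also all phases that depend on the outcomes alone, since these are absorbed in $\phi'$.

Let $\mathcal M=\F_2^{w\times w}$. From here on, programs are over $\mathcal M$ and take the outcomes so far as their input. Matrix registers are measured using the pairing $\tr(ZZ')$, which is the standard one up to a transposition of the outcome.

\begin{claim}\label{claim:gadget}
Let $\omega$ be a program of size $\ell$, and let $U,V\in\mathcal M$ be functions of the unmeasured registers. Using $2\ell w^2$ fresh bits, one can add the phase
\[
 \tr(U\omega V)+\tr(\nu U)+\tr(\nu'V),
\]
where $\nu,\nu'$ are programs of size $\ell+1$. We call this step $\mathsf G(U,\omega,V)$.
\end{claim}
\begin{proof}
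Write $\omega=e_1^\top M^{-1}e_\ell$, where $M$ is affine in the outcomes. Take a fresh row $u\in\mathcal M^{1\times\ell}$ and a fresh column $v\in\mathcal M^{\ell\times1}$, and add the phase $\tr(uMv+ue_\ell V+Ue_1^\top v)$. Measure $u$ and $v$, with outcomes $u'$ (a column) and $v'$ (a row). The sum over $u$ forces $Mv=e_\ell V+u'$, which leaves the phase
\[
 \tr\big((Ue_1^\top+v')\,M^{-1}(e_\ell V+u')\big).
\]
This has the stated form, with $\nu=e_1^\top M^{-1}u'$ and $\nu'=v'M^{-1}e_\ell$. These two programs are obtained from $\omega$ by adding a new sink and a new source, respectively.
\end{proof}

Pad the product with identities so that $t$ is a power of two, and place its factors at the bottom of a complete binary tree. For a node $I$, let $A_I$ be the product of the factors $A_i(\sigma)$ below it.

\smallskip\noindent\emph{Start.} Take a fresh $x\in\F_2^r$, add the phase $\langle P,x\rangle$, and measure $P$ with outcome $o_0$. This forces $x=\sigma+o_0$. Hence $A_i(\sigma)=Z_i+\omega_i$, where $Z_i$ is a linear function of $x$ and $\omega_i=A_i(o_0)$ is a program of size 2.

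\smallskip\noindent\emph{Going up.} Let $I$ have children $J,J'$, and suppose that $A_J=X+\omega$ and $A_{J'}=X'+\omega'$. Here $X=Z_J$ and $X'=Z_{J'}$ are held in unmeasured registers, and $\omega,\omega'$ are programs. Take fresh $Y,Z_I\in\mathcal M$. Add the phase $\tr(Y(Z_I+XX'))$, and run $\mathsf G(X,\omega',Y)$ and $\mathsf G(Y,\omega,X')$. The total phase added is
\[
 \tr\big(Y(Z_I+XX'+X\omega'+\omega X'+\nu_2+\nu_3)\big)+\tr(\nu_1X)+\tr(\nu_4X')
\]
for programs $\nu_1,\dots,\nu_4$. Measuring $Y$ with outcome $\hat Y$ removes the first term and forces
\begin{equation}\label{eq:ZI}
 Z_I=XX'+X\omega'+\omega X'+\nu_2+\nu_3+\hat Y .
\end{equation}
Thus $A_I=Z_I+\omega_I$, where $\omega_I=\omega\omega'+\nu_2+\nu_3+\hat Y$. Program sizes obey $\ell\mapsto4\ell+O(1)$ from one level to the next, so they remain $O(t^2)$.

After the root is processed, every unmeasured register holds a definite value, and $D(\sigma)=\tr Z_{\mathrm{root}}+\tr\omega_{\mathrm{root}}$. So the accumulated phase can be written as
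\begin{equation}\label{eq:debt}
 D(\sigma)+\sum_I\tr(\zeta_IZ_I),
\end{equation}
where $\zeta_{\mathrm{root}}$ is the identity and all the $\zeta_I$ are programs of size $O(t^2)$.

\smallskip\noindent\emph{Going down.} We remove the terms of the internal nodes from~\eqref{eq:debt}, starting at the root. Measure $Z_I$ with outcome $\hat Z$, and put $\zeta=\zeta_I+\hat Z$. By~\eqref{eq:ZI}, the term of $I$ becomes
\[
 \tr(\zeta Z_I)=\tr(X'\zeta X)+\tr(\omega'\zeta X)+\tr(\zeta\omega X'),
\]
up to a function of the outcomes. Run $\mathsf G(X',\zeta,X)$ to cancel the first summand. What remains is linear in $X$ and $X'$, and is absorbed in $\zeta_J$ and $\zeta_{J'}$. Sizes now obey $\ell\mapsto2\ell+O(t^2)$, so they remain $O(t^3)$.

\smallskip\noindent\emph{Finish.} Only the terms of the $Z_i$ are left, and these are linear in $x$. The phase is therefore $D(\sigma)+\langle\zeta^*,x\rangle$, where $\zeta^*\in\F_2^r$ is a function of the outcomes. Measure $x=\sigma+o_0$ with outcome $\hat x$. The final phase is $D(\sigma)+\langle\sigma,\zeta^*+\hat x\rangle$, so we may take $\Lambda'=\zeta^*+\hat x$.

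We used $O(t)$ steps $\mathsf G$, and $O(r+t^4w^2)$ bits in all. This number is even, because registers were introduced in pairs. To reach any larger even $n$, multiply $\phi$ and $\phi'$ by copies of $(-1)^{z_1z_2}$ on new variables; this function is fixed by $\Had$.
\end{proof}

\begin{corollary}\label{cor:extremal}
There is a constant $c_1$ such that, for large $m$ and every even $n\ge m^{c_1}$, the instance~\eqref{eq:instance} satisfies $g=\epsilon\,\Had f$ for every choice of the functions $y_j$.
\end{corollary}
\begin{proof}
Apply \cref{lem:embed} to the trace of \cref{lem:relation}. Multiply~\eqref{eq:embed} by $\widehat{\Psi_0}(\sigma)$ and sum over $\sigma$.
\end{proof}

\subsection{Collisions Are Scarce}\label{sec:collisions}

We say that $P$ \emph{collides} with a set $S\subseteq\mathcal P$ on block $j$ if $P_{[j]}=P'_{[j]}$ for some $P'\in S\setminus\{P\}$. For $P\in S$, let $X_P$ be the set of blocks on which $P$ collides with $S$. For $R\in\F_q[Y_0,\dots,Y_{m-1}]$, write
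\[
 R[P]=R\big(P(X),P(\gamma X),\dots,P(\gamma^{m-1}X)\big)\in\F_q[X].
\]
Our first lemma says that the code expands. Its proof adapts the method of Guruswami, Umans and Vadhan~\cite{GUV09} and of Kalev and Ta-Shma~\cite{KT22}.

\begin{lemma}\label{lem:expand}
If $S\subseteq\mathcal P$ and $|S|\le2^{m/2}$, then $\sum_{P\in S}|X_P|\le2A|S|$.
\end{lemma}
\begin{proof}
We first show that if $S$ is nonempty, then some $P\in S$ has $|X_P|\le A$. A multilinear $R$ has $2^m$ coefficients, and the condition $R[P]=0$ consists of $m\kappa+1$ linear equations on them. So some nonzero multilinear $R$ satisfies $R[P]=0$ for all $P\in S$. Choose one of least degree. It is not constant, so we can write $R=R_0+Y_iR_1$, where $R_1\ne0$ and $R_0,R_1$ involve only $Y_0,\dots,Y_{i-1}$. By minimality, $R_1[P]\ne0$ for some $P\in S$.

Suppose that $P'\in S\setminus\{P\}$ agrees with this $P$ on block $j$. Let $u\ge0$ be least such that $P$ and $P'$ differ at $\gamma^{j(\kappa+1)+u}$. Then $2m\le u\le\kappa$, since $P-P'$ has at most $\kappa$ roots. At $\alpha=\gamma^{j(\kappa+1)+u-i}$, the arguments $Y_0,\dots,Y_{i-1}$ are the same for $P$ and $P'$, while $Y_i$ is not. Since $R[P](\alpha)=R[P'](\alpha)=0$, it follows that $R_1[P](\alpha)=0$. Different blocks give different roots $\alpha$, because $0\le u-i\le\kappa$. Hence $|X_P|\le\deg R_1[P]\le m\kappa=A$.

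Removing such elements one at a time, we order $S$ so that each element collides with the later ones on at most $A$ blocks. If $k\ge2$ elements share a value on a block, they contribute $k\le2(k-1)$ to $\sum_P|X_P|$, and $k-1$ of them collide there with a later element. The bound follows.
\end{proof}

The second lemma is the list-recovery argument of Guruswami and Rudra~\cite{GR08}, with our parameters.

\begin{lemma}\label{lem:list}
If $S\subseteq\mathcal P$ and $|S|\le2^{m/2}$, then at most $q^m$ elements of $\mathcal P$ collide with $S$ on more than $12\Delta$ blocks.
\end{lemma}
\begin{proof}
Consider the points $(P'(\alpha),P'(\gamma\alpha),\dots,P'(\gamma^{m-1}\alpha))$, for $P'\in S$ and $\alpha=\gamma^{j(\kappa+1)+i}$ with $j<L$ and $i<m$. There are at most $|S|Lm<2^m$ of them. Vanishing to order $m$ at one point imposes $\binom{2m-1}{m}$ linear conditions, and $\binom{4m}{m}\ge2^m\binom{2m-1}m$. So some nonzero $R$ of total degree at most $3m$ vanishes to order $m$ at all these points.

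Each block on which $P$ collides with $S$ gives $m$ roots of $R[P]$, each of multiplicity at least $m$. Since $\deg R[P]\le3m\kappa=12\Delta m^2$, more than $12\Delta$ such blocks force $R[P]=0$.

The polynomial $X^{q-1}-\gamma$ is irreducible over $\F_q$~\cite{GR08}, and $P(\gamma X)\equiv P(X)^q$ modulo it. So $R[P]=0$ makes the residue of $P$ a root of $R(Y,Y^q,\dots,Y^{q^{m-1}})$. As $3m<q$, this is a nonzero polynomial of degree less than $q^m$. As $\kappa<q-1$, distinct $P$ have distinct residues.
\end{proof}

\subsection{Bounding the Fourier Coefficients}\label{sec:moments}

\begin{lemma}\label{lem:bias}
Fix any $z$ inputs of $\Gamma_i$ to arbitrary values, and let the others be uniform. Then
\[
 |\E\,\Gamma_i|\le\beta_i(z):=\min\big\{1,\;\big(z/(k_i3^{h_i})\big)^{k_i}\big\}.
\]
\end{lemma}
\begin{proof}
At every input, exactly one of the four signed terms of $\sort$ disagrees with the value of $\sort$. Call the two variables of that term \emph{idle}, and the other two \emph{sensitive}. Consider three maps: flip the sensitive one of $x_1,x_2$; flip the sensitive one of $x_3,x_4$; flip both idle variables. Each negates exactly two agreeing terms, and so negates $\sort$. The first two are involutions, because which of $x_1,x_2$ is sensitive depends only on $x_3,x_4$, and vice versa. The third exchanges the idle and sensitive pairs, so it is a bijection too.

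We define $3^h$ maps for $\sort_h$ recursively. Use one of the three maps at the root to choose the children to be negated, and apply one of the maps for $\sort_{h-1}$ to each chosen child. By induction, these maps are bijections that negate $\sort_h$, and at any input they flip pairwise disjoint sets of variables.

Now fix $z'$ inputs of $\sort_h$, and let $\Omega_+,\Omega_-$ be the parts of the resulting subcube on which $\sort_h=1$ and $\sort_h=-1$. Each point of $\Omega_+$ is sent into $\Omega_-$ by all but at most $z'$ of the bijections. By averaging, $|\Omega_-|\ge(1-z'/3^h)|\Omega_+|$, and likewise with the signs exchanged. So the bias of $\sort_h$ is at most $z'/3^h$. Multiply over the $k_i$ copies and apply the AM--GM inequality.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $b=2^{19}m\log q$. For large $m$ and every $1\le\ell\le2^{m/2}$,
\[
 \Big(\sum_{S\subseteq\mathcal P,\,|S|=\ell}|\widehat\mu(S)|^b\Big)^{1/b}\le\big(2^{1-m/2}\big)^\ell .
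\]
\end{lemma}
\begin{proof}
Fix $S$ of size $\ell$. A leaf is \emph{stale} for $P\in S$ if, in the evaluation of $\Psi(P)$, it selects a block in $X_P$. Let $z_P\le|X_P|$ be the number of stale leaves. Condition on all the pointer functions, and on the data values $y_j(P_{[j]})$ with $P\in S$ and $j\in X_P$. Every leaf that is not stale reads a value that no other leaf or element of $S$ reads. These values are independent uniform signs, so \cref{lem:bias} gives
\[
 |\widehat\mu(S)|\le\E\prod_{P\in S}\beta_1(z_P)\,\beta_2(z_P),
\]
where the expectation is over the pointers.

\smallskip\noindent\emph{The factors $\beta_2$.} By \cref{lem:expand}, at least half of the elements of $S$ have $|X_P|\le4A$. Since $k_23^{h_2}\ge128m^2\delta=8A$, each of them has $\beta_2(z_P)\le2^{-m}$. So the factors $\beta_2$ always contribute at most $2^{-m\ell/2}$.

\smallskip\noindent\emph{The factors $\beta_1$.} Call $P\in S$ \emph{heavy} if $|X_P|>Q$. By \cref{lem:expand}, at most $\ell/A$ elements are heavy. Among the others, choose a maximal sequence $P^1,\dots,P^t$ in which each element collides with its predecessors on at most $12\Delta$ blocks.

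Condition on the pointer values read by $P^1,\dots,P^{i-1}$, which determine $z_{P^1},\dots,z_{P^{i-1}}$. All but at most $12\Delta$ of the pointer values read by $P^i$ are still uniform and independent. The expected number of stale leaves among these is at most $|X_{P^i}|/Q\le1$, so the probability that at least $\Delta$ of them are stale is at most $1/\Delta!$. Otherwise $z_{P^i}\le13\Delta=52\delta\le k_13^{14}/4$. The conditional expectation of $\beta_1(z_{P^i})$ is thus at most $4^{-k_1}+1/\Delta!\le2^{-k_1}$. Bounding the remaining factors $\beta_1$ by $1$, we get
\begin{equation}\label{eq:coef}
 |\widehat\mu(S)|\le2^{-k_1t}\,2^{-m\ell/2}.
\end{equation}

\smallskip\noindent\emph{Counting.} We count the sets $S$ that give a particular $t$. There are at most $N^t$ choices for the sequence. Since $N\le2^A$, there are at most $2N^{\ell/A}\le2^{\ell+1}$ choices for the heavy elements. By maximality, every remaining element collides with $\{P^1,\dots,P^t\}$ on more than $12\Delta$ blocks, so \cref{lem:list} leaves at most $(q^m+1)^\ell$ choices for these. The number of sets is therefore at most $2N^t(4q^m)^\ell$.

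Finally, $k_1b=2\kappa\log q$, so $N2^{-k_1b}\le\frac12$. Together with~\eqref{eq:coef}, this gives
\[
 \sum_{|S|=\ell}|\widehat\mu(S)|^b\le2(4q^m)^\ell\,2^{-bm\ell/2}\sum_{t\ge0}\big(N2^{-k_1b}\big)^t\le(16q^m)^\ell\,2^{-bm\ell/2}.
\]
The lemma follows because $16q^m\le2^b$.
\end{proof}

\subsection{Small Coefficients Fool Circuits: Proof of Theorem~\ref{thm:fool}}\label{sec:fool}

In this subsection $b\ge2$ is arbitrary. Let $a=b/(b-1)\in(1,2]$ and $\tau=\sqrt{a-1}$, so that $1/\sqrt b\le\tau\le1$. For $h\colon\{\pm1\}^N\to\mathbb C$, let $\nabla_ih(x)=h(x^{\oplus i})-h(x)$, where $x^{\oplus i}$ is $x$ with bit $i$ flipped, and let $\nabla_S=\prod_{i\in S}\nabla_i$. These operators commute with $T_\rho$. For $0<\lambda\le1$, define
\[
 G_\lambda h(x)=\Big(\sum_{S\subseteq[N]}\big(\lambda^{|S|}\,|\nabla_Sh(x)|\big)^a\Big)^{1/a},\qquad
 \|h\|_{(\lambda)}=\big(\E\,(G_\lambda h)^2\big)^{1/2}.
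\]
The latter is a norm. It increases with $\lambda$, and it dominates $\|h\|_2$ because of the term $S=\emptyset$. We need three of its properties: it behaves well under products, it is bounded on circuits, and it is contracted by complex noise.

\begin{lemma}\label{lem:product}
We have $G_{\lambda^2/3}(hh')\le G_\lambda h\cdot G_\lambda h'$ pointwise.
\end{lemma}
\begin{proof}
Iterating $\nabla_i(hh')=h\nabla_ih'+h'\nabla_ih+\nabla_ih\nabla_ih'$ gives $\nabla_S(hh')=\sum_{U\cup V=S}\nabla_Uh\,\nabla_Vh'$. The sum has $3^{|S|}$ terms, and $|U|+|V|\le2|S|$ in each. By H\"older's inequality,
\[
 \big((\lambda^2/3)^{|S|}|\nabla_S(hh')|\big)^a\le\sum_{U\cup V=S}\big(\lambda^{|U|}|\nabla_Uh|\big)^a\big(\lambda^{|V|}|\nabla_Vh'|\big)^a .
\]
Now sum over $S$.
\end{proof}

\begin{lemma}\label{lem:circuitnorm}
If $F$ is $\beta$-critical and $\lambda=1/(64\beta)$, then $\|F\|_{(\lambda)}\le\sqrt2$ and $\|T_{1+\lambda}F\|_{(\lambda)}\le\sqrt2$.
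\end{lemma}
\begin{proof}
A decision tree of depth $t$ is a sum of at most $2^t$ indicators of subcubes of codimension at most $t$. Each such indicator $h$ has $\sum_S|\nabla_Sh|\le2^t$ pointwise, so the tree has $\sum_S|\nabla_Sh|\le4^t$. Let $\pi=2\lambda$, and let $R$ be the set of free variables of a $\pi$-random restriction. Since $\Pr[S\cup S'\subseteq R]\ge\pi^{|S|+|S'|}$,
\begin{equation}\label{eq:l1}
 \E_x\Big(\sum_S\pi^{|S|}|\nabla_SF(x)|\Big)^2\le\E_{R,x}\Big(\sum_{S\subseteq R}|\nabla_SF(x)|\Big)^2\le\sum_{t\ge0}16^t(\pi\beta)^t=2 .
\end{equation}
This proves the first bound, as the $\ell_a$ norm is at most the $\ell_1$ norm. For the second, note that $T_{1+\lambda}=\prod_i(1-\frac\lambda2\nabla_i)$ and $\nabla_i^2=-2\nabla_i$. Hence
\[
 \sum_S\lambda^{|S|}|\nabla_ST_{1+\lambda}F|\le\sum_S\big(\lambda+\tfrac\lambda2+\lambda^2\big)^{|S|}|\nabla_SF|\le\sum_S\pi^{|S|}|\nabla_SF|,
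\]
and~\eqref{eq:l1} applies again.
\end{proof}

The next lemma is a vector-valued form of the complex hypercontractivity of Beckner and Weissler~\cite{Bec75,Wei79}.

\begin{lemma}\label{lem:rhombus}
If $|\mathrm{Re}\,\rho|+|\mathrm{Im}\,\rho|/\tau\le1$, then $\|T_\rho h\|_{(\lambda)}\le\|h\|_{(\lambda)}$ for every $h$.
\end{lemma}
\begin{proof}
Since $T_\rho$ commutes with each $\nabla_S$, it suffices to show that $T_\rho$ contracts the norm $(\E\|\mathbf h(x)\|_{\ell_a}^2)^{1/2}$ on vector-valued functions $\mathbf h=(h_j)_j$. We can apply the noise to one bit at a time, so assume $N=1$. Then $T_\rho$ is affine in $\rho$, and by convexity we need only check the four corners $\pm1$ and $\pm i\tau$ of the region. The corners $\pm1$ give isometries. For the other two, Minkowski's inequality, hypercontractivity and $a\le2$ give, in turn,
\begin{align*}
 \big(\E\|T_{\pm i\tau}\mathbf h\|_{\ell_a}^2\big)^{1/2}
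 &\le\Big(\sum_j\|T_{\pm i\tau}h_j\|_2^a\Big)^{1/a}=\Big(\sum_j\|T_{\tau}h_j\|_2^a\Big)^{1/a}\\
 &\le\Big(\sum_j\|h_j\|_a^a\Big)^{1/a}\le\big(\E\|\mathbf h\|_{\ell_a}^2\big)^{1/2}.\qedhere
\end{align*}
\end{proof}

We can now approximate circuits in this norm. Related conformal-mapping arguments on the cube appear in~\cite{MN14,EI20}.

\begin{lemma}\label{lem:approx}
Let $F$ be $\beta$-critical, $\lambda=1/(64\beta)$ and $\vartheta=(\lambda/3)^{2\sqrt b}$. For every integer $K\ge1$ there is a real polynomial $\widetilde F$ of degree less than $K$ with $\|F-\widetilde F\|_{(\lambda)}\le\sqrt2\,e^{-\vartheta K}/\vartheta$.
\end{lemma}
\begin{proof}
Define $\varphi(w)=\tanh(\frac\tau2\operatorname{artanh}w)$ on the open unit disc. Write $\frac\tau2\operatorname{artanh}w=u+iv$, so that $|2v|<\tau\pi/4$. Then
\[
 \varphi(w)=\frac{\sinh2u+i\sin2v}{\cosh2u+\cos2v},\qquad
 \frac{|\mathrm{Im}\,\varphi(w)|}{1-|\mathrm{Re}\,\varphi(w)|}=\frac{|\sin2v|}{e^{-2|u|}+\cos2v}\le\tan\frac{\tau\pi}4\le\tau .
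\]
So $\varphi$ maps the disc into the region of \cref{lem:rhombus}. Expand
\[
 T_{\varphi(w)}T_{1+\lambda}F=\sum_{k\ge0}F_k\,w^k .
\]
By \cref{lem:circuitnorm,lem:rhombus}, the left-hand side has norm at most $\sqrt2$ throughout the disc. Cauchy's estimate gives $\|F_k\|_{(\lambda)}\le\sqrt2$. Since $\varphi(0)=0$ and $\varphi$ has real coefficients, $F_k$ is a real polynomial of degree at most $k$.

Let $w_1\in(0,1)$ satisfy $\varphi(w_1)=1/(1+\lambda)$, so that the series sums to $F$ at $w_1$. We have $\frac{1-w_1}{1+w_1}=(\frac{\lambda}{2+\lambda})^{2/\tau}$, and hence $1-w_1\ge\vartheta$. Take $\widetilde F=\sum_{k<K}F_kw_1^k$ and sum the geometric tail.
\end{proof}

\begin{proof}[Proof of \cref{thm:fool}]
Let $C$ be the circuit. Apply \cref{fact:brav} with $\nu$ the average of $\mu$ and the uniform distribution, to obtain $p$, $E$ and $D$. Then $E=1$ with probability at most $2\eta$ under either distribution. Since $p$ has degree at most $D$, we have $|p|\le G_\lambda p\le W:=(4N+2)^D$ for every $\lambda\le1$.

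By \cref{fact:crit}, both $E$ and $C(1-E)$ are $\beta$-critical for some $\beta=(\log(s/\eta))^{O(d)}$. Put $\lambda=1/(64\beta)$, $\lambda_1=\lambda^2/3$ and $\lambda_2=\lambda_1^2/3$. \cref{lem:approx} gives a polynomial $\widetilde E$ of degree $(\log(s/\eta))^{O(d\sqrt b)}$ with $\|E-\widetilde E\|_{(\lambda)}\le\eta/W$. Following Braverman, define
\[
 u=p(1-\widetilde E)=C(1-E)+p(E-\widetilde E),\qquad v=u(2-u).
\]
If $c_0$ is large enough, then $\deg v\le B^{\sqrt b}$ and $B\ge1/\lambda_2$.

Let $C'=C\vee E$. Where $C'=0$ we have $p=0$, and hence $u=v=0$. Where $C'=1$ we have $1-v=(1-u)^2$. So, everywhere,
\[
 C'-v=(C'-u)^2=\big(E-p(E-\widetilde E)\big)^2 .
\]
In particular $v\le C'$, and $\E[C'-v]\le2\Pr[E=1]+2\eta^2\le5\eta$.

It remains to show that $\mu$ fools $v$. By \cref{lem:product,lem:circuitnorm},
\[
 \|u\|_{(\lambda_1)}\le\sqrt2+W\|E-\widetilde E\|_{(\lambda)}\le3 .
\]
By \cref{lem:product} again and Cauchy--Schwarz, $\E\,G_{\lambda_2}v\le\|u\|_{(\lambda_1)}\|2-u\|_{(\lambda_1)}\le15$. Since $|\widehat v(S)|\le\E|\nabla_Sv|$, Minkowski's inequality shows that the vector $(\lambda_2^{|S|}\widehat v(S))_S$ has $\ell_a$ norm at most $15$. H\"older's inequality and the hypothesis on $\mu$ now give
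\[
 |\E_\mu v-\E v|=\Big|\sum_{1\le|S|\le\deg v}\widehat v(S)\,\widehat\mu(S)\Big|\le15\sum_{\ell\ge1}\Big(\frac{\eta}{B\lambda_2}\Big)^\ell\le30\eta .
\]
Therefore
\[
 \E_\mu C\ge\E_\mu C'-2\eta\ge\E_\mu v-2\eta\ge\E v-32\eta\ge\E\,C-37\eta .
\]
The same argument for the negation of $C$ gives the reverse inequality.
\end{proof}

\subsection{Putting it together: Proof of Theorem~\ref{thm:main}}\label{sec:together}

\begin{proof}[Proof of \cref{thm:main}]
Let $c_1$ be as in \cref{cor:extremal}, and set $c=1/(3c_1)$ and $m=\lfloor n^{1/c_1}\rfloor$, so that $n^c=O(m^{1/3})$. Draw $f$ as in~\eqref{eq:instance}. By \cref{cor:extremal}, $f$ is bent and $g=\epsilon\,\Had f$.

Each entry of $f$ and $g$ is a fixed entry of $\Psi$, possibly negated. So $C(f,\Had f)=C_+(\Psi)$ and $C(f,-\Had f)=C_-(\Psi)$, where $C_+$ and $C_-$ have the size and depth of $C$, and $C_-(\Psi_0,\Psi_1)=C_+(\Psi_0,-\Psi_1)$. In particular, $C_+$ and $C_-$ accept a uniformly random table with the same probability.

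We apply \cref{thm:fool} with $b=2^{19}m\log q$ and $\eta=2^{-m/4}$, taking $s$ to be the larger of $N$ and the size of $C$. Then $d\le m\le\log s$, and since $\log N=\poly(m)$,
\[
 \log B=O\big(d\,(n^c/d+\log m)\big)=O(m^{1/3}\log m),\qquad\sqrt b=O\big(\sqrt{m\log m}\big).
\]
For large $m$ this gives $B^{\sqrt b}\le2^{m/2}$ and $\eta/B\ge2^{1-m/2}$, so \cref{lem:moments} supplies the hypothesis. Hence $|\E_\mu C_+-\E_\mu C_-|\le80\cdot2^{-m/4}\le2^{-n^c}$.
\end{proof}

\begin{proof}[Proof of \cref{cor:oracle}]
Let $O$ hold one extremal instance $(f_n,g_n)$ for each even $n$, and let the language be $\{1^n:\forr(f_n,g_n)=1\}$. The Forrelation algorithm decides it exactly with one query~\cite{Aar10,GS26}. On input $1^n$, with the rest of the oracle fixed, a $\mathsf{PH}$ machine is a circuit of constant depth and size $2^{\poly(n)}$ in $(f_n,g_n)$~\cite{FSS84}. By \cref{thm:main}, it errs on some extremal instance once $n$ is large. Enumerate the machines and defeat each one at a fresh length, larger than every length fixed or queried so far, filling the other lengths with arbitrary extremal instances.
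\end{proof}

\appendix

\section{In passing: the Majority generator fools \texorpdfstring{$\mathsf{AC}^0$}{AC0}}\label{app:nw}

Fefferman and Umans~\cite{FU10} proposed separating $\mathsf{BQP}$ from $\mathsf{PH}$ by showing that the Nisan--Wigderson generator with the Majority predicate fools $\mathsf{AC}^0$. Majority is not hard enough on average for the usual hybrid argument, but \cref{thm:fool} does not need one.

\begin{theorem}
For all constants $p,k\ge1$ there is a $c'>0$ such that the following holds for each fixed $d$ and all large $w$. Let $S_1,\dots,S_M\subseteq[t]$ have size $w$ and pairwise intersections of size at most $p$, where $t+M\le w^k$. For uniform $y\in\{\pm1\}^t$, the string $(y,\Maj(y_{S_1}),\dots,\Maj(y_{S_M}))$ fools circuits of depth $d$ and size $\exp(w^{c'/d})$ with error at most $w^{-c'}$.
\end{theorem}
\begin{proof}
Consider the Fourier coefficient indexed by seed bits $U\subseteq[t]$ and outputs $I\subseteq[M]$, where $1\le\ell=|U|+|I|\le w^{1/10}$. For $i\in I$, let $V_i$ be the part of $S_i$ that lies in $U$ or in some $S_j$ with $j\in I\setminus\{i\}$. Then $|V_i|\le p\ell$. Averaging over the bits in $S_i\setminus V_i$ shows that the coefficient equals
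\[
 \sum\ \prod_{i\in I}\widehat{\Maj}(U_i),
\]
where the sum is over all choices of $U_i\subseteq V_i$ whose symmetric difference is $U$.

Put $\theta=\sqrt p\,w^{-9/20}$. By symmetry and Parseval's identity, $|\widehat{\Maj}(U_i)|\le\binom w{|U_i|}^{-1/2}\le\theta^{|U_i|}$. Also $|\widehat{\Maj}(\emptyset)|\le w^{-1/2}\le\theta$. In each term of the sum, $\sum_i\max\{|U_i|,1\}\ge\max\{|U|,|I|\}\ge\ell/2$. So the coefficient has absolute value at most
\[
 \theta^{\ell/4}\prod_{i\in I}\sum_{U_i\subseteq V_i}\theta^{|U_i|/2}\le\big(\theta^{1/4}e^{p\ell\sqrt\theta}\big)^\ell\le w^{-\ell/10}.
\]
There are at most $w^{k\ell}$ coefficients at level $\ell$, so for $b=20k$ their $\ell_b$ norm is at most $w^{-\ell/20}$. Apply \cref{thm:fool} with $\eta=w^{-1/40}$, choosing $c'<1/40$ small enough that $B\le w^{1/40}$ and $B^{\sqrt b}\le w^{1/10}$.
\end{proof}

\end{document}
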